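\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\alg}{\mathsf{alg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\inj}{\mathrm{inj}}

\title{Low-Degree Algorithms for Spin Glasses are\\ First-Order Methods on Every Domain}
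\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that any energy which a degree $D$ polynomial of the disorder reaches in a mean-field spin glass, on any set of configurations, can also be reached with $D$ evaluations of the gradient. No symmetry of the polynomial or of the set is assumed. We then determine the best energy reachable with $k$ gradient evaluations on an arbitrary compact set. For every vector spin model on a product space, including the Potts and bipartite Ising spin glasses, this gives the exact threshold for constant-degree and Lipschitz algorithms, and a message passing algorithm attains it.
\end{abstract}

\section{Introduction}

We ask how well an algorithm can maximize a mean-field spin glass Hamiltonian over a given set. A configuration is a matrix $x\in\R^{m\times N}$ with rows $x^1,\dots,x^m$. The disorder is a finite list $g=(G_\ell)$ of independent tensors $G_\ell\in(\R^N)^{\otimes p_\ell}$, $p_\ell\geq1$, with i.i.d.\ standard Gaussian entries. Given arrays $c_\ell\in(\R^m)^{\otimes p_\ell}$, the Hamiltonian is
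\[
H_g(x)=\sum_\ell N^{-(p_\ell-1)/2}\sum_{a\in[m]^{p_\ell}}c_{\ell,a}\,\langle G_\ell,\,x^{a_1}\otimes\dots\otimes x^{a_{p_\ell}}\rangle .
\]
Its covariance is
\[
\E[H_g(x)H_g(y)]=N\xi(xy^\top/N),\qquad \xi(R)=\sum_\ell\langle c_\ell,R^{\otimes p_\ell}c_\ell\rangle .
\]
For $m=1$ this is the mixed $p$-spin model. Larger $m$ gives the Potts, multi-species and other vector spin glasses. We assume nothing about the convexity or parity of $\xi$. The model, meaning $m$ and the $c_\ell$, stays fixed as $N\to\infty$.

We write $\|\cdot\|$ for the Euclidean norm of any array and $|x|_2=\|x\|/\sqrt N$. The unit ball $\B$ and the distance $\dist$ refer to $|\cdot|_2$. Let $\Lip(g)$ be the Lipschitz constant of $H_g/N$ on $2\B$. The injective norm $\|G_\ell\|_{\inj}$, which is the largest inner product of $G_\ell$ with a product of unit vectors, is $O(\sqrt N)$ with Gaussian tails. We may therefore fix a constant $\Lambda$ such that $\PP[\Lip(g)>\Lambda]$ and $\E(\Lip(g)-\Lambda)_+$ are both $e^{-\Omega(N)}$.

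The best known algorithms build their output from small orthogonal increments. Subag \cite{Sub} introduced this idea on the sphere, and message passing versions for the cube were found in \cite{Mon19,AMS,Sel24}. In the other direction, Gamarnik and Jagannath \cite{GJ} proved that message passing misses the maximum of even pure $p$-spin models with $p\geq 4$, provided that near-maximizers on the solid cube lie near its corners. Sellke \cite{Sel20} verified this hypothesis by running Subag's walk inside faces, an argument which applies to every bounded polytope with $e^{o(N^2)}$ faces. His walk shows how to gain energy in such a polytope, but not how much can be gained.

Sharp answers have been found on special domains. Huang and Sellke used a branching overlap gap property to bound the energy of Lipschitz algorithms, for even mixtures on the sphere and the cube \cite{HS21} and for products of spheres \cite{HS23}. Their bounds match the values reached by message passing. Obstructions to low-degree polynomials appear in \cite{GJW,HS25,Sel25}; see \cite{Mon26} for a survey. The match in \cite{HS21,HS23} is found by analyzing an algorithm and an obstruction separately and comparing the resulting variational problems. This leaves open whether stable algorithms can beat gradient-based ones on some other domain, and what the threshold is there.

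Our first result is that they cannot. A \emph{$k$-query algorithm} does not see $g$. It chooses points $u_0,\dots,u_{k-1}\in\R^{m\times N}$ one at a time and learns $\nabla H_g(u_r)$ after choosing $u_r$. It may use an independent random seed and arbitrary measurable computations. For a function $f$ with values in $\R^{m\times N}$, let $\bar f$ denote the point of $\B$ nearest to $f$.

\begin{theorem}\label{thm:sim}
Fix the model, an integer $D\geq1$ and $L,\eps>0$. The following holds for all large $N$ and every $\R^{m\times N}$-valued polynomial $f$ of degree at most $D$ with $\E|f(g)|_2^2\leq L$. There is a $D$-query algorithm which returns a list of tensors $g'$ having the same law as $g$, such that $x=\bar f(g')$ satisfies
\[
\E\,|H_g(x)-H_{g'}(x)|\leq\eps N .
\]
\end{theorem}

In words, the query algorithm makes up an instance $g'$ and runs the polynomial on it. The output has exactly the right law, so it obeys whatever constraints the polynomial obeys, and it does as well on the true instance as on the invented one. The number $D$ of queries cannot be lowered, as we check at the end of Section~\ref{sec:threshold}.

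Theorem~\ref{thm:sim} also covers stable algorithms. Let $\cA$ be any measurable map from $g$ and a seed to $\B$. Let $\tau_D(\cA)$ be its $L^2$ distance, in the norm $|\cdot|_2$, from the polynomials of degree at most $D$ in $g$ whose coefficients may depend on the seed. If $\cA$ is $\kappa$-Lipschitz in $g$ for the Euclidean norms, then $\E\|\nabla\cA\|^2\leq mN\kappa^2$ and the Hermite expansion gives $\tau_D(\cA)^2\leq m\kappa^2/D$.

We next compute what $k$ queries can achieve. The answer is a control problem in which the random tensors have been replaced by $k$ linear fields.

\begin{definition}
A \emph{$k$-chain} is a sequence of random $m\times N$ matrices $x_0,z_0,x_1,\dots,z_{k-1},x_k$ such that $x_rx_s^\top=0$ for $r\neq s$, $|x_0+\dots+x_k|_2\leq2$, and each $z_r$ is a standard Gaussian matrix independent of the terms preceding it. We set
\begin{equation}\label{eq:notation}
y_r=x_0+\dots+x_r,\qquad \rho_r=y_ry_r^\top/N,\qquad \Delta_0=\nabla\xi(\rho_0),\qquad \Delta_r=\nabla\xi(\rho_r)-\nabla\xi(\rho_{r-1}).
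\end{equation}
The \emph{energy} of the chain is $\cE=\frac1N\sum_{r<k}\langle\Delta_r^{1/2}z_r,\,y_k-y_r\rangle$. For nonempty compact $K\subseteq\B$,
\[
\ALG_k(K)=\sup_{k\text{-chains}}\E\big[\cE-\Lambda\dist(y_k,K)\big].
\]
\end{definition}

\begin{theorem}\label{thm:threshold}
Fix the model, $k\geq1$ and $L,\eps>0$. For all large $N$ and every nonempty compact $K\subseteq\B$:
\begin{enumerate}
\item Some $k$-query algorithm outputs $x\in K$ with $H_g(x)/N\geq\ALG_k(K)-\eps$ with probability at least $1-\eps$.
\item Every $k$-query algorithm with output $x\in K$ satisfies $H_g(x)/N\leq\ALG_k(K)+\eps$ with probability $1-e^{-\Omega_{k,\eps}(N)}$.
\item Every polynomial $f$ of degree at most $k$ with $\E|f|_2^2\leq L$ satisfies, with probability at least $1-\eps$,
\[
H_g(\bar f)/N\leq\ALG_k(K)+\Lambda\dist(\bar f,K)+\eps .
\]
\item Every $K$-valued algorithm $\cA$ satisfies $\E H_g(\cA)/N\leq\ALG_k(K)+2\Lambda\tau_k(\cA)+\eps$.
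\end{enumerate}
\end{theorem}

The set $K$ may be any polytope, with no bound on its number of faces, or any set of vertices. In Section~\ref{sec:product} we take $K=S^N$ for a compact $S\subseteq\R^m$. There $\ALG_k(K)$ converges to the value of a single-site control problem, and the supremum over $k$ is approached by algorithms which are both efficient and Lipschitz (Theorem~\ref{thm:product}). Hence bounded numbers of queries, constant-degree polynomials and Lipschitz algorithms all have the same threshold in every such model. The limiting free energy of these models was identified recently \cite{CHI}. To our knowledge their algorithmic threshold was not known, even for the Potts and bipartite Ising spin glasses.

The proof of Theorem~\ref{thm:sim} rests on one observation. A polynomial of degree $s$ can be sensitive to low-rank changes of $g$ in only boundedly many directions of $\R^N$. These directions are detected by random contractions of its gradient, which are polynomials of degree $s-1$. Iterating gives a tower of polynomials of degrees $D,D-1,\dots,0$. We observe noisy versions of them from the bottom up, and thereby discover the output in $D+1$ orthogonal pieces. The change in $\nabla H_g$ caused by each new piece is almost independent of all that has been observed, so the answer to a true query can stand in for it.

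The closest earlier results are those of Montanari and Wein \cite{MW}, who proved that constant-degree polynomials are no better than message passing in rank-one matrix estimation, and of Jones and Pesenti \cite{JP} on iterative algorithms. Both expand permutation-symmetric polynomials in diagrams. In estimation a polynomial can be symmetrized by averaging, but averaging is not available for a non-convex objective or a set without symmetry. Decomposing a Gaussian polynomial by descending through its degrees recalls the regularity lemmas of \cite{Kan,DS}, and finding a dominant subspace by random contractions is standard in numerical linear algebra \cite{HMT}. Our treatment of adaptive queries uses Bolthausen's conditioning technique \cite{Bol}, as do the oracle lower bounds of \cite{SER,CMW}.

Two limitations should be noted. The degree is fixed as $N\to\infty$. Also, on a general set our query algorithms need not be efficient or stable, so there parts 3 and 4 of Theorem~\ref{thm:threshold} are only upper bounds.

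\section{Proof of Theorem~\ref{thm:sim}}\label{sec:sim}

Below $C$ denotes a constant depending only on the model and on $k$ or $D$. Let $\cH$ be the Euclidean space in which $g$ lives, and write $H_g(x)=\langle g,\phi(x)\rangle$. For a subspace $\cS\subseteq\cH$, let $P_\cS$ be the orthogonal projection onto it and $\gamma_\cS$ its standard Gaussian measure. We use the inequalities of Talagrand \cite{Tal} and Gross \cite{Gro}: for a standard Gaussian measure $\gamma$,
\begin{equation}\label{eq:TG}
W_2^2(\nu,\gamma)\leq2\KL(\nu\|\gamma)\leq\int\|\nabla\Psi\|^2\,d\nu .
\end{equation}
The first holds for every probability measure $\nu$, and the second when $d\nu/d\gamma\propto e^{-\Psi}$ with $\Psi$ locally Lipschitz.

Let $c_\ell^{i,v}$ be the contraction of the $i$-th index of $c_\ell$ with $v\in\R^m$. For symmetric $\rho$ the matrix $\nabla\xi(\rho)$ is symmetric and
\begin{equation}\label{eq:gradxi}
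v^\top\nabla\xi(\rho)v=\sum_{\ell}\sum_{i\leq p_\ell}\big\langle c_\ell^{i,v},\,\rho^{\otimes(p_\ell-1)}c_\ell^{i,v}\big\rangle .
\end{equation}
In particular the matrices $\Delta_r$ in \eqref{eq:notation} are positive semidefinite. We begin by expanding $\phi$ along a sequence of orthogonal increments.

\begin{definition}
A \emph{flag} consists of subspaces $\{0\}=V_{-1}\subseteq V_0\subseteq\dots\subseteq V_k\subseteq\R^N$ and matrices $x_0,\dots,x_k$, such that the rows of $x_r$ lie in $V_r\cap V_{r-1}^\perp$ and $|y_k|_2\leq2$. We keep the notation \eqref{eq:notation} and let $\Pi_r$ be the projection onto $V_r^\perp$. For $r\geq0$ let $\cT_r\subseteq\cH$ be spanned by the product tensors with at most one factor outside $V_r$, and put $\cT_{-1}=\{0\}$. Define a linear map $J_r:\R^{m\times N}\to\cH$ and a vector $e_r\in\cH$ by
\[
J_rw=\partial_{w\Pi_r}\phi(y_r)-\partial_{w\Pi_r}\phi(y_{r-1}),\qquad e_r=\phi(y_r)-\phi(y_{r-1})-\partial_{x_r}\phi(y_{r-1}),
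\]
where the subtracted terms are omitted for $r=0$. Finally let $\cS_r$ be spanned by $e_r$ and the range of $J_r$.
\end{definition}

\begin{lemma}\label{lem:flag}
Every flag satisfies $J_r^*J_rw=\Delta_rw\Pi_r$ and $\cS_r\subseteq\cT_r\cap\cT_{r-1}^\perp$. Moreover
\begin{equation}\label{eq:expand}
\phi(y_k)=\sum_{r\leq k}e_r+\sum_{r<k}J_r(y_k-y_r),
\end{equation}
and each term on the right has norm at most $C\sqrt N$.
\end{lemma}

\begin{proof}
If the rows of $w$ are orthogonal to those of $y$ and $y'$, differentiating the covariance gives $\langle\partial_w\phi(y),\partial_w\phi(y')\rangle=\langle w,\nabla\xi(yy'^\top/N)w\rangle$. Since $y_ry_{r-1}^\top=N\rho_{r-1}$, we get $\|J_rw\|^2=\langle w,\Delta_rw\Pi_r\rangle$, which is the first claim.

Expand $J_rw$ and $e_r$ into product tensors using $y_r=y_{r-1}+x_r$. Each product has at most one factor outside $V_r$. For $r\geq1$, each product in $J_rw$ contains a row of $w\Pi_r$ and a row of $x_r$, and each product in $e_r$ contains two rows of $x_r$. So each has two factors in $V_{r-1}^\perp$ and is orthogonal to $\cT_{r-1}$.

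Finally $\partial_{x_s}\phi(y_{s-1})=\sum_{r<s}J_rx_s$ for $s\geq1$. Summing over $s$ gives \eqref{eq:expand}, and the norm bounds follow from $|y_k|_2\leq2$.
\end{proof}

The spaces $\cT_r$ increase, so the $\cS_r$ are mutually orthogonal. Suppose $h\sim\gamma_{\cS_r}$, and let $z'$ be an independent standard Gaussian matrix. Writing $+$ for the pseudoinverse, Lemma~\ref{lem:flag} shows that
\begin{equation}\label{eq:whiten}
z=(\Delta_r^{1/2})^+J_r^*h+z'-\Delta_r^+\Delta_rz'\Pi_r
\end{equation}
is a standard Gaussian matrix with $\Delta_r^{1/2}z\Pi_r=J_r^*h$.

Next we recall how Gaussian conditioning applies to queries. Suppose each $V_r$ is determined by an independent seed and the projections $P_{\cT_s}g$ for $s<r$. By induction on $r$,
\begin{equation}\label{eq:fresh}
\text{given the seed and $(P_{\cT_s}g)_{s<r}$, the projection of $g$ onto $\cT_{r-1}^\perp$ is standard Gaussian.}
\end{equation}
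This applies when $V_r$ is spanned by the rows of the queries $u_0,\dots,u_r$, because $\nabla H_g(u_r)$ depends on $g$ only through $P_{\cT_r}g$. It lets us run any chain on the true Hamiltonian.

\begin{lemma}\label{lem:run}
For every $k$-chain, some $k$-query algorithm produces matrices with the same joint law as the chain, such that $\E|H_g(y_k)-N\cE|\leq C\sqrt N$.
\end{lemma}

\begin{proof}
At step $r$, draw $x_r$ from its conditional law given the earlier terms, and let $V_r$ be spanned by the rows of $x_0,\dots,x_r$. If $r<k$, query $\nabla H_g(y_r)$. This gives
\[
J_r^*g=\big(\nabla H_g(y_r)-\nabla H_g(y_{r-1})\big)\Pi_r,
\]
with the second gradient omitted for $r=0$. Define $z_r$ by \eqref{eq:whiten} with $h=P_{\cS_r}g$, for which $J_r^*h=J_r^*g$. By \eqref{eq:fresh}, $z_r$ is standard Gaussian and independent of the earlier terms, so the joint law is correct. By \eqref{eq:expand} we have $H_g(y_k)-N\cE=\sum_r\langle g,e_r\rangle$. By \eqref{eq:fresh} again, each summand is conditionally a centered Gaussian of variance at most $CN$.
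\end{proof}

Conversely, a flag whose increments see almost fresh disorder gives rise to a chain. In the next lemma $g$ need not be Gaussian.

\begin{lemma}\label{lem:linearize}
Let $g$ be a random element of $\cH$, and let $(V_r,x_r)_{r\leq k}$ be a random flag adapted to a filtration $(\cF_r)$. Suppose $P_{\cS_r}g$ is $\cF_{r+1}$-measurable for $r<k$, and
\[
\E\,W_2^2\big(\mathrm{Law}(P_{\cS_r}g\mid\cF_r),\,\gamma_{\cS_r}\big)\leq\delta^2\qquad\text{for all }r\leq k .
\]
Then on an extension of the probability space there are $z_0,\dots,z_{k-1}$ which form a $k$-chain with the $x_r$, such that $\E|H_g(y_k)-N\cE|\leq C\sqrt N(1+\delta)$.
\end{lemma}

\begin{proof}
Using new independent randomness for each $r$, choose $h_r$ so that given $\cF_r$ the pair $(P_{\cS_r}g,h_r)$ is an optimal coupling of the two laws above. Define $z_r$ from $h_r$ by \eqref{eq:whiten}. The terms preceding $z_r$ are functions of $\cF_r$ and of the randomness added at earlier steps. Given these, $z_r$ is standard Gaussian, so we have a chain. By \eqref{eq:expand},
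\[
H_g(y_k)-N\cE=\sum_{r\leq k}\langle h_r,e_r\rangle+\sum_{r\leq k}\big\langle P_{\cS_r}g-h_r,\ e_r+J_r(y_k-y_r)\big\rangle .
\]
The first sum has expected absolute value at most $C\sqrt N$, and the second at most $C\sqrt N\delta$.
\end{proof}

To verify the hypothesis of Lemma~\ref{lem:linearize} we need a fact about Gaussian tensors with arbitrary covariance. It says that if two indices have no preferred directions, then no rank-one tensor carries a constant fraction of the norm.

\begin{lemma}\label{lem:tensor}
Let $T$ be a centered Gaussian tensor of order three, and let $M_i$ be its flattening with rows labelled by the $i$-th index. Then for an absolute constant $C$,
\[
\E\|T\|_{\inj}^8\leq C\,(\E\|T\|^2)^3\max_{i=1,2}\big\|\E[M_iM_i^\top]\big\| .
\]
\end{lemma}

\begin{proof}
For a unit vector $w$, let $A$ be the matrix obtained by contracting the third index of $T$ with $w$. Then
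\[
\|A\|_{\mathrm{op}}^4\leq\tr\big((AA^\top)^2\big)=\langle Q,w^{\otimes4}\rangle\leq\|Q\|,\qquad Q_{c_1c_2c_3c_4}=\sum_{a,a',b,b'}T_{abc_1}T_{a'bc_2}T_{a'b'c_3}T_{ab'c_4}.
\]
Hence $\|T\|_{\inj}^8\leq\|Q\|^2$. The number $\|Q\|^2$ is obtained by placing $T$ at each vertex of a three-dimensional cube and contracting the $i$-th indices along the edges in direction $i$. By Wick's formula, $\E\|Q\|^2$ is a sum over the $105$ pairings of the vertices. The term of a pairing is the expectation of the same contraction, with an independent copy of $T$ assigned to each pair.

Fix a pairing and a vertex. The neighbors of this vertex in directions $1$ and $2$ cannot both be its partner. So some edge in a direction $i\in\{1,2\}$ joins independent copies $T$ and $T'$. Contracting that edge first produces $M_i^\top M_i'$, and
\[
\E\|M_i^\top M_i'\|^2=\big\|\E[M_iM_i^\top]\big\|^2 .
\]
In the remaining contraction no tensor is contracted with itself. Repeated use of Cauchy--Schwarz therefore bounds it by the product of the Euclidean norms of its seven tensors. The term is thus at most $\|\E[M_iM_i^\top]\|\,(\E\|T\|^{12})^{1/2}$, and $\E\|T\|^{12}\leq C(\E\|T\|^2)^6$.
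\end{proof}

We come to the main step, which finds a chain inside any polynomial.

\begin{proposition}\label{prop:main}
Let $f$ be as in Theorem~\ref{thm:sim} and let $\eta\in(0,1)$. For $N\geq N_0(D,L,\eta)$ there is a $D$-chain, defined jointly with $g$, such that
\[
\E|y_D-\bar f(g)|_2\leq C\eta,\qquad \E|H_g(y_D)-N\cE|\leq C\eta N .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a tower of polynomials.} For $s=D,D-1,\dots,0$ we define an $n_s\times N$ matrix $F_s$ whose entries are polynomials of degree at most $s$ in $g$. We start with $F_D=f/\eta$ and $n_D=m$.

Given $F_s$ and a matrix $\zeta$ of the same shape, let $T_s(\zeta)=\nabla_g\langle F_s,\zeta\rangle\in\cH$. Let $M_{\ell,i}(\zeta)$ be the flattening of its $\ell$-th tensor, with rows labelled by the $i$-th index. Let $B_s$ be the matrix with $N$ rows formed by writing all the $M_{\ell,i}(\zeta)$ side by side, as $\ell,i$ vary and $\zeta$ runs over the standard basis. The entries of $B_s$ are first derivatives of $F_s$. Moreover, for a standard Gaussian $\zeta$,
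\[
\Gamma_s:=B_sB_s^\top=\sum_{\ell,i}\E_\zeta\big[M_{\ell,i}(\zeta)M_{\ell,i}(\zeta)^\top\big].
\]
We let the $n_{s-1}$ rows of $F_{s-1}$ be the vectors $B_s\omega_{s,j}$, where the $\omega_{s,j}$ are new independent standard Gaussian vectors. Write $\omega$ for the collection of all of them.

With $p=\max_\ell p_\ell$, we choose the sizes by
\[
L_D=\max(1,L/\eta^2),\qquad n_{s-1}=\big\lceil(L_s/\eta^2)^8\big\rceil,\qquad L_{s-1}=pD\,n_{s-1}L_s .
\]
They do not depend on $N$ or $f$. We have $\tr\Gamma_s\leq p\|\nabla_gF_s\|^2$ and $\E\|\nabla_gF_s\|^2\leq D\,\E\|F_s\|^2$. So by induction $\E\|F_s\|^2\leq L_sN$ and $\E\tr\Gamma_s\leq pDL_sN$. Each $B_s$ has degree at most $D$ in $(g,\omega)$ jointly, so Gaussian hypercontractivity gives
\begin{equation}\label{eq:moments}
\E(\tr\Gamma_s+N)^6\leq C(L_sN)^6 .
\end{equation}

\emph{Step 2: the flag.} Let $\zeta_r,\zeta_r'$ be further independent standard Gaussian matrices. For $r=0,\dots,D$ in turn we observe
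\[
O_r=F_r+\zeta_r,\qquad O_r'=(\bar f+N^{1/4}\zeta_r')Q_r,\qquad P_{\cS_r}g .
\]
Here $V_r$ is the span of the rows of $O_0,\dots,O_r$, and $Q_r$ is the projection onto $V_r\cap V_{r-1}^\perp$. We put $x_r=O_r'$, unless this would make $|y_r|_2>2$, in which case $x_r=0$. This defines $\cS_r$ before the third observation is made. Let $\cF_r$ be generated by $\omega$ and all observations up to and including $O_r'$. The flag is adapted, and $P_{\cS_r}g$ is $\cF_{r+1}$-measurable.

The total noise $N^{1/4}\sum_r\zeta_r'Q_r$ has mean squared norm at most $m\sqrt N\sum_sn_s$. So with probability $1-o(1)$ no $x_r$ is reset to zero, and $y_D$ equals $\bar f-\bar f\Pi_D$ plus this noise. Since $O_D\Pi_D=0$ and $\bar f$ is a multiple of $f$ by a factor at most one, $\|\bar f\Pi_D\|\leq\|f\Pi_D\|\leq\eta\|\zeta_D\|$. Hence $\E|y_D-\bar f|_2\leq C\eta$ for large $N$.

\emph{Step 3: the posterior.} Each observation is made through a channel determined by the earlier ones. By Bayes' rule, the law of $g$ given $\cF_r$ is carried by the affine space on which the projections onto $\cS_0,\dots,\cS_{r-1}$ take their observed values. Its density with respect to the Gaussian measure of that space is proportional to $e^{-\Psi_r}$, where
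\[
\Psi_r(h)=\sum_{s\leq r}\Big(\frac12\|O_s-F_s(h)\|^2+\frac1{2\sqrt N}\|O_s'-\bar f(h)Q_s\|^2\Big).
\]
The subspace $\cS_r$ is parallel to this affine space by Lemma~\ref{lem:flag}. Apply \eqref{eq:TG} on each translate of $\cS_r$, and average using the convexity of $W_2^2$. This gives
\begin{equation}\label{eq:fisher}
\E\,W_2^2\big(\mathrm{Law}(P_{\cS_r}g\mid\cF_r),\,\gamma_{\cS_r}\big)\leq\E\|P_{\cS_r}\nabla\Psi_r(g)\|^2 .
\end{equation}
At the true disorder,
\[
-\nabla\Psi_r(g)=\sum_{s\leq r}T_s(\zeta_s)+N^{-1/4}\sum_{s\leq r}(\nabla\bar f(g))^*(\zeta_s'Q_s).
\]
The matrix $\zeta_s'$ is independent of $(g,Q_s)$, and $\|\nabla\bar f\|\leq\|\nabla f\|$. So the second sum, with its prefactor, has mean squared norm at most $CL\sqrt N$. Also $T_0=0$ because $F_0$ does not depend on $g$. It remains to bound $P_{\cS_r}T_s(\zeta_s)$ for $1\leq s\leq r$.

\emph{Step 4: the new directions have little influence.} For $T\in\cH$, let $\|T\|_{(s)}$ be the largest inner product of $T$ with a product of unit vectors, at least two of which lie in $V_{s-1}^\perp$. We claim that
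\begin{equation}\label{eq:blocks}
\|P_{\cS_r}T\|\leq C\|T\|_{(s)}\qquad\text{for }1\leq s\leq r .
\end{equation}
Choose an orthonormal basis of the row space of each of $x_0,\dots,x_r$. This gives at most $m(D+1)$ basis vectors, and we call those coming from $x_r$ new. By the proof of Lemma~\ref{lem:flag}, $\cS_r$ lies in an orthogonal sum of at most $C$ subspaces of two kinds. The first kind is spanned by one product of basis vectors, at least two of them new. In the second kind one factor ranges over $V_r^\perp$, and the others are fixed basis vectors, at least one of them new. In both cases two factors lie in $V_{r-1}^\perp\subseteq V_{s-1}^\perp$, which proves \eqref{eq:blocks}. Note that $C$ does not depend on the sizes $n_s$.

Now condition on $g,\omega,\zeta_0,\dots,\zeta_{s-1}$. Then $\Pi_{s-1}$ is fixed and $T_s(\zeta_s)$ is a centered Gaussian. Take one of its tensors of order at least two, apply $\Pi_{s-1}$ to two of the indices, and group the other indices into a single (possibly trivial) one. The resulting tensor has mean squared norm at most $\tr\Gamma_s$, and its first two flattenings satisfy $\E[M_iM_i^\top]\preceq\Pi_{s-1}\Gamma_s\Pi_{s-1}$. The Euclidean norm is monotone on positive semidefinite matrices. Summing Lemma~\ref{lem:tensor} over the choices of tensor and indices thus yields
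\begin{equation}\label{eq:eighth}
\E\|T_s(\zeta_s)\|_{(s)}^8\leq C\,\E\big[(\tr\Gamma_s)^3\,\|\Pi_{s-1}\Gamma_s\Pi_{s-1}\|\big].
\end{equation}

Given $B_s$, the rows of $O_{s-1}$ are independent with law $N(0,\Gamma_s+I)$. Their empirical covariance $\widehat\Gamma=O_{s-1}^\top O_{s-1}/n_{s-1}$ is annihilated by $\Pi_{s-1}$. Therefore
\[
\E\|\Pi_{s-1}\Gamma_s\Pi_{s-1}\|^2\leq\E\|\Gamma_s+I-\widehat\Gamma\|^2\leq\frac2{n_{s-1}}\,\E(\tr\Gamma_s+N)^2 .
\]
By Cauchy--Schwarz and \eqref{eq:moments}, the right side of \eqref{eq:eighth} is at most $C(L_sN)^4n_{s-1}^{-1/2}$. Hence
\[
\E\|T_s(\zeta_s)\|_{(s)}^2\leq CL_sN\,n_{s-1}^{-1/8}\leq C\eta^2N .
\]
Together with \eqref{eq:blocks}, this bounds \eqref{eq:fisher} by $C\eta^2N$ for large $N$. Lemma~\ref{lem:linearize} now supplies the chain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Proposition~\ref{prop:main} gives a joint law for a disorder and a $D$-chain. Run this chain on the true Hamiltonian as in Lemma~\ref{lem:run}, using $D$ queries. Then draw $g'$ from the conditional law of the disorder given the chain. The pair consisting of $g'$ and the chain has the joint law of Proposition~\ref{prop:main}. In particular $g'$ has the law of $g$.

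Let $x=\bar f(g')$. By Lemma~\ref{lem:run} and Proposition~\ref{prop:main}, both $H_g(y_D)$ and $H_{g'}(y_D)$ are within $C\eta N$ of $N\cE$ in $L^1$ for large $N$. Since $\E|y_D-x|_2\leq C\eta$, replacing $y_D$ by $x$ changes each of them by at most $C\Lambda\eta N+o(N)$ in $L^1$. Taking $\eta$ small completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:threshold}}\label{sec:threshold}

Lemma~\ref{lem:run} turns chains into query algorithms. The next lemma goes the other way. A query algorithm need not know in advance how its output will decompose along its queries, but this decomposition carries only $O(\log N)$ bits.

\begin{lemma}\label{lem:query}
Let $x\in K$ be the output of a $k$-query algorithm, and let $t\in\R$. Suppose that the event $\{H_g(x)\geq tN,\ \Lip(g)\leq\Lambda\}$ has probability at least $e^{-\theta N}$. Then there is a $k$-chain with deterministic $\rho_0,\dots,\rho_k$ such that $|y_k|_2\leq1$, $\dist(y_k,K)\leq C/\sqrt N$, and
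\[
\E\,\cE\geq t-C\sqrt{\theta+N^{-1}\log N}.
\]
\end{lemma}

\begin{proof}
Let $u_0,\dots,u_{k-1}$ be the queries, put $u_k=x$, and let $V_r$ be spanned by the rows of $u_0,\dots,u_r$. Let $\cF_r$ be generated by the seed and $(P_{\cT_s}g)_{s<r}$. Choose an $\cF_r$-measurable orthonormal basis of $V_r\cap V_{r-1}^\perp$ for each $r$. Expand the rows of $x$ in the resulting basis of $V_k$, and round every coordinate towards zero to an integer.

The dimensions of the $V_r$ and the rounded coordinates together take at most $N^C$ values. So for one of these values, the part of the given event on which it occurs has probability at least $N^{-C}e^{-\theta N}$. Let $\mathbb Q$ be the law conditioned on this part. Then $\KL(\mathbb Q\|\PP)\leq\theta N+C\log N$.

Under $\mathbb Q$, let $x_r$ be the matrix with these fixed coordinates in the basis of $V_r\cap V_{r-1}^\perp$. This is an adapted flag with deterministic $\rho_r$, and it satisfies $|y_k|_2\leq1$ and $\|y_k-x\|\leq C$. Also $P_{\cS_r}g$ is $\cF_{r+1}$-measurable. Under $\PP$, the projection of $g$ onto $\cT_{r-1}^\perp$ is standard Gaussian given $\cF_r$, by \eqref{eq:fresh}. The chain rule for relative entropy therefore gives
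\[
\E_{\mathbb Q}\KL\big(\mathrm{Law}_{\mathbb Q}(P_{\cS_r}g\mid\cF_r)\,\big\|\,\gamma_{\cS_r}\big)\leq\KL(\mathbb Q\|\PP).
\]
By \eqref{eq:TG}, Lemma~\ref{lem:linearize} applies under $\mathbb Q$ with $\delta^2=2\theta N+C\log N$. Since $H_g(y_k)\geq tN-C\Lambda\sqrt N$ holds $\mathbb Q$-almost surely, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
All error terms below are uniform in $K$ and in the algorithm. The normalized energies are bounded by $2\Lip(g)$ and hence uniformly integrable, and $|\ALG_k(K)|\leq C$.

For part 2, take $t=\ALG_k(K)+\eps$ in Lemma~\ref{lem:query}. If $\theta$ is a small multiple of $\eps^2$ and $N$ is large, its conclusion contradicts the definition of $\ALG_k(K)$. So the event in the lemma has probability less than $e^{-\theta N}$.

For part 1, run a nearly optimal chain by Lemma~\ref{lem:run} and output the point $x\in K$ nearest to $y_k$. Then $\E H_g(x)/N\geq\ALG_k(K)-o(1)$. Part 2 gives $\E(H_g(x)/N-\ALG_k(K))_+=o(1)$. Together these show that $H_g(x)/N-\ALG_k(K)\to0$ in $L^1$.

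For part 3, apply Theorem~\ref{thm:sim} with a vanishing error, and output the point $x\in K$ nearest to $\bar f(g')$. With probability $1-o(1)$,
\[
H_g(x)/N\geq H_{g'}(\bar f(g'))/N-\Lambda\dist(\bar f(g'),K)-o(1).
\]
Part 2 bounds the left side, and $g'$ has the law of $g$.

For part 4, fix the seed and let $f$ be the Hermite expansion of $\cA$ truncated at degree $k$. Then $\E|f|_2^2\leq1$ and $\dist(\bar f,K)\leq|\cA-\bar f|_2\leq|\cA-f|_2$. By part 3,
\[
\E H_g(\cA)/N\leq\ALG_k(K)+2\Lambda\,\E|\cA-f|_2+o(1).
\]
Averaging over the seed completes the proof.
\end{proof}

We can now see that Theorem~\ref{thm:sim} needs all $D$ queries. Take $m=1$, $\xi(t)=t^2$ and $K=\B$. For a chain as in Lemma~\ref{lem:query}, put $a_r=|x_r|_2$. Then $\Delta_r=2a_r^2$ and
\[
\cE=\sqrt2\sum_{r<s}a_ra_sA_{rs},\qquad A_{rs}=\frac{\langle z_r,x_s\rangle}{\sqrt N\,\|x_s\|},
\]
where $A_{rs}=0$ if $r=k$ or $x_s=0$. The vectors $z_r/\sqrt N$ are nearly orthonormal, and $z_r$ is independent of $x_s$ for $s\leq r$. So up to a vanishing error $A$ is a strictly upper triangular contraction of size $k+1$. The numerical radius of such a matrix is at most $\cos\frac\pi{k+2}$ by \cite{HH}. Thus $k$ queries reach energy at most $\sqrt2\cos\frac\pi{k+2}+o(1)$. On the other hand, by the semicircle law, a combination of Chebyshev polynomials of degree at most $D$ in $(G+G^\top)/\sqrt{8N}$, applied to a fixed vector, reaches $\sqrt2\cos\frac\pi{D+2}$.

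\section{The Threshold on Product Spaces}\label{sec:product}

Let $S$ be a nonempty compact subset of the unit ball of $\R^m$, and let $S^N$ be the set of matrices with all columns in $S$. The Potts spin glass has $S$ equal to the standard basis and $\xi(R)=\sum_{a,b}R_{ab}^2$. The bipartite Ising model has $S=\{\pm2^{-1/2}\}^2$ and $\xi(R)=R_{11}R_{22}$. On such sets the threshold is a single-site quantity and can be reached efficiently.

\begin{definition}
Consider a filtration $\cF_0\subseteq\dots\subseteq\cF_k$, an $S$-valued random vector $X$, and standard Gaussian vectors $Z_0,\dots,Z_{k-1}$ in $\R^m$, where $Z_r$ is $\cF_{r+1}$-measurable and independent of $\cF_r$. Consider also deterministic matrices $0\preceq\rho_0\preceq\dots\preceq\rho_{k-1}$ satisfying
\[
\rho_r\preceq\E[M_rM_r^\top],\qquad M_r=\E[X\mid\cF_r].
\]
With $\Delta_r$ as in \eqref{eq:notation}, let $\alg_k(S)$ be the supremum over all these data of
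\begin{equation}\label{eq:single}
\sum_{r<k}\E\langle\Delta_r^{1/2}Z_r,X\rangle .
\end{equation}
Set $\alg(S)=\sup_k\alg_k(S)$.
\end{definition}

For $S=\{\pm1\}$ this is a discrete-time form of the control problem in \cite{AMS}, with the constraint on the second moment relaxed to an inequality. Replacing $X$ by a random point of $S$ with conditional mean $X$ shows that $S$ and its convex hull have the same value. In particular the solid and discrete cubes do.

\begin{theorem}\label{thm:product}
For every $k\geq1$ we have $\ALG_k(S^N)\to\alg_k(S)$ as $N\to\infty$. Moreover, for every $\eps>0$ there is an algorithm using $O_\eps(1)$ gradient evaluations and $O_\eps(N)$ further arithmetic operations, whose output $y$ satisfies
\[
\dist(y,S^N)\leq\eps,\qquad H_g(y)/N\geq\alg(S)-\eps
\]
with probability $1-o(1)$. With probability $1-o(1)$ this output agrees with that of an $O_\eps(1)$-Lipschitz algorithm.
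\end{theorem}

Rounding the columns of $y$ gives a point of $S^N$ at a cost of $O(\eps)$ in energy. A Lipschitz algorithm is close to a polynomial of bounded degree. So Theorems~\ref{thm:threshold} and~\ref{thm:product} show that $\alg(S)$ is the exact threshold for bounded numbers of queries, for constant-degree polynomials and for Lipschitz algorithms, as the allowed distance to $S^N$ tends to zero.

\begin{proof}[Proof of Theorem~\ref{thm:product}]
\emph{The upper bound.} By part 1 of Theorem~\ref{thm:threshold} and Lemma~\ref{lem:query}, there are chains with deterministic $\rho_r$ such that $\dist(y_k,S^N)\leq C/\sqrt N$ and $\E\,\cE\geq\ALG_k(S^N)-o(1)$. Choose a column uniformly at random. Let $Y_r$, $Z_r$ and $X$ be that column of $y_r$, of $z_r$, and of the point of $S^N$ nearest to $y_k$. Then $Z_r$ is standard Gaussian and independent of $(Y_{\leq r},Z_{<r})$. We also have
\[
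\E[Y_rY_r^\top]=\rho_r,\qquad \E[XY_r^\top]=\rho_r+o(1),\qquad \E\,\cE=\sum_{r<k}\E\langle\Delta_r^{1/2}Z_r,X\rangle+o(1).
\]

Take a subsequence realizing $\limsup\ALG_k(S^N)$ along which the $\rho_r$ and the joint law of these vectors converge. Independence persists in the limit. Since $X$ is bounded and the other vectors are bounded in $L^2$, the expectations involving $X$ converge. By Fatou's lemma, the limit satisfies $\E[Y_rY_r^\top]\preceq\rho_r=\E[XY_r^\top]$. Let $\cF_r=\sigma(Y_{\leq r},Z_{<r})$. Expanding $\E[(M_r-Y_r)(M_r-Y_r)^\top]\succeq0$ gives
\[
\E[M_rM_r^\top]\succeq2\rho_r-\E[Y_rY_r^\top]\succeq\rho_r .
\]
The limit is therefore admissible, and $\limsup\ALG_k(S^N)\leq\alg_k(S)$.

\emph{Orthogonal increments at one site.} Fix admissible data. We construct adapted vectors $X_0,\dots,X_{k-1}$, with partial sums $Y_r$, such that
\begin{equation}\label{eq:orth}
\E[Y_rY_r^\top]=\rho_r,\qquad \E[(X-Y_r)X_s^\top]=0\quad\text{for }s\leq r .
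\end{equation}
Start from $Y_{-1}=0$ and $\rho_{-1}=0$. At step $r$ put $W=M_r-Y_{r-1}$ and $d=\rho_r-\rho_{r-1}$. By \eqref{eq:orth} at the previous step, $\Sigma:=\E[WW^\top]=\E[M_rM_r^\top]-\rho_{r-1}\succeq d$. Adjoin to $\cF_r$ an independent standard Gaussian vector $\chi$, and set
\[
X_r=d\,\Sigma^+W+(d-d\,\Sigma^+d)^{1/2}\chi .
\]
Then $\E[X_rX_r^\top]=\E[(X-Y_{r-1})X_r^\top]=d$, and $\E[X_rX_s^\top]=0$ for $s<r$. This proves \eqref{eq:orth}. Finally put $X_k=X-Y_{k-1}$. The vectors $X_0,\dots,X_k$ are mutually uncorrelated, in the sense that $\E[X_rX_s^\top]=0$ for $r\neq s$, and they sum to $X$.

By sampling sequentially we may assume $X_r=h_r(Z_{<r},\chi_{\leq r})$, where the $\chi_r$ are independent standard Gaussian vectors. We now make three small changes. First add a little independent noise to each $X_r$, so that $\E[X_rX_r^\top]\succ0$. Next approximate each $h_r$ in $L^2$, much more finely, by a piecewise linear Lipschitz function. Then restore exact orthogonality by the Gram--Schmidt procedure in $L^2$. Redefine $\rho_r=\E[Y_rY_r^\top]$ and replace $X$ by $Y_k$ in \eqref{eq:single}. We obtain Lipschitz functions $h_r$ and orthogonal, nondegenerate increments. The vector $Y_k$ is arbitrarily close to $X$ in $L^2$, and the value \eqref{eq:single} has changed by an arbitrarily small amount.

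\emph{The lower bound.} Define a $k$-chain as follows. Apply $h_r$ to the columns of $z_{<r}$ and of independent Gaussian seed matrices. Multiply the result by $\Pi_{r-1}$, the projection away from the rows of $x_0,\dots,x_{r-1}$, to get $x_r$. As before, reset $x_r$ to zero if $|y_r|_2$ would exceed $2$.

The columns before projection are i.i.d., so their Gram matrices converge to those of the $X_r$. By orthogonality and nondegeneracy, the projections change each $x_r$ by $o(1)$ in $|\cdot|_2$, and with probability $1-o(1)$ no reset occurs. Hence $\cE$ converges to the modified value of \eqref{eq:single}, in probability and in $L^1$. Similarly $\dist(y_k,S^N)$ converges to the $L^2$ norm of the Euclidean distance from $Y_k$ to $S$. This proves $\liminf\ALG_k(S^N)\geq\alg_k(S)$.

Choose $k$ and the data so that the value is close to $\alg(S)$, and run this chain as in Lemma~\ref{lem:run}. The output $y=y_k$ has the required energy and distance to $S^N$. Apart from the $k$ gradient evaluations, we only apply fixed functions to $N$ columns and do linear algebra on boundedly many vectors in $\R^N$. This takes $O_\eps(N)$ operations.

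\emph{Stability.} Consider the event that $\|G_\ell\|_{\inj}\leq C\sqrt N$ for all $\ell$, that the seed matrices and the $z_r$ have norm $O_\eps(\sqrt N)$, and that all the Gram matrices above lie in a small fixed neighborhood of their limits. It has probability $1-o(1)$. Fix the seed, and compare two disorders $g,g'$ in this event. For $u,u'\in2\B$,
\[
\|\nabla H_g(u)-\nabla H_{g'}(u')\|\leq C\big(\|g-g'\|+\|u-u'\|\big).
\]
Applying $h_r$ to columns is Lipschitz. So is multiplication by $\Pi_r$, jointly in the matrix being projected and in $x_0,\dots,x_r$, because the Gram matrices are uniformly nondegenerate.

It remains to consider the pseudoinverses in \eqref{eq:whiten}. On our event $\rho_0\succ0$ and $\rho_r\succ\rho_{r-1}$. By \eqref{eq:gradxi}, the kernel of $\Delta_r$ then consists of the $v$ for which $c_\ell^{i,v}=0$ for all $i$ and all $\ell$ with $p_\ell\geq2$ (for all $\ell$ when $r=0$). This kernel does not depend on the Gram matrices, so the pseudoinverses are smooth functions of them.

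By induction on $r$, the output is an $O_\eps(1)$-Lipschitz function of $g$ on our event. Kirszbraun's theorem extends it to a Lipschitz function on all of $\cH$, which completes the proof.
\end{proof}

\end{document}
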